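\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lap}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ha}{\mathcal{H}^2}
\newcommand{\Ts}{\mathsf{T}}
\newcommand{\Ball}{\mathbf{B}}
\newcommand{\Disc}{\mathbf{D}}
\newcommand{\one}{\mathbf{1}}
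\newcommand{\Fh}{\hat{F}}
\newcommand{\gh}{\hat{\gamma}}
\newcommand{\Dh}{\hat{\Delta}}
\newcommand{\Ut}{\tilde{U}}
\newcommand{\tn}[1]{{|\!|\!|#1|\!|\!|}}

\title[A compactness theorem for matrix regularizations]{A compactness theorem for matrix regularizations and the classical limit of quantum minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that a bound on the discrete mean curvature forces hermitian
  matrices to converge to a surface. If the matrices are bounded, have size
  $O(1/\hbar)$, and their discrete Laplacians are bounded in the rescaled
  trace norm, then a subsequence converges to a two-dimensional rectifiable
  varifold of bounded first variation. Its tangent planes and mean curvature
  are the limits of the commutators and double commutators, and its
  multiplicities are integers when the discrete area element tends to one.
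  This is the matrix analogue of Allard's compactness theorem. No underlying
  surface or quantization map is assumed.

  As a consequence, every sequence of non-commuting critical points of the
  unitary matrix action of Arnlind, Hoppe and Kontsevich, with bounded action
  and size tending to infinity, subconverges to a non-zero stationary varifold
  in a flat torus. The main tools are a monotonicity formula and a Sobolev
  inequality that hold uniformly in the size of the matrices.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\noindent A closed oriented surface in $\R^m$ can be approximated by finite
matrices \cite{Hop82,BMS94}. The embedding coordinates become hermitian
$N\times N$ matrices $X_1,\ldots,X_m$, with $N$ of order $1/\hbar$, while the
Poisson bracket and the integral become
\begin{align*}
  \{A,A'\}=\frac{1}{i\hbar}[A,A'],\qquad \tau(A)=2\pi\hbar\Tr A.
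\end{align*}
Arnlind, Hoppe and Huisken \cite{AHH12} showed that the Riemannian geometry of
the surface can be read off from these matrices. For instance, when the
symplectic form is the area form, the matrices
\begin{align}\label{eq:intro}
  \gh^2=\sum_{i<j}\{X_i,X_j\}^2,\qquad
  \Dh X_i=\sum_{j}\{X_j,\{X_j,X_i\}\}
\end{align}
approximate the constant $1$ and the mean curvature vector. Their motivation
was to recognize the geometry of solutions of the matrix equations of membrane
theory. Their theorems, however, start from a surface together with a
regularization of it, and a solution of a matrix equation comes with neither.
One would like to know whether the equations themselves produce a surface.

The question is clearest for minimal surfaces. Critical points of
$\tau(\gh^2)$, the bosonic action of the IKKT model \cite{IKKT97}, are called
quantum minimal surfaces, and a number of examples have been constructed
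\cite{AH10,AH13,AHK19}. For unitary matrices $Z_1,\ldots,Z_n$ and the action
\begin{align}\label{eq:action}
  S(Z)=N\sum_{a<b}\Tr\big([Z_a,Z_b]^*[Z_a,Z_b]\big),
\end{align}
Arnlind, Hoppe and Kontsevich conjectured that the finite limits of critical
values, as $N\to\infty$, come from minimal surfaces in the flat torus
\cite[Conjecture 6.2]{AHK19}. There are also several prescriptions for
attaching a shape to given matrices, by eigenvalue sequences \cite{Shi04},
Dirac zero modes \cite{BD12} or coherent states \cite{Ish15}. To our knowledge
it has not been shown that general solutions have a limit which is
two-dimensional, let alone minimal.

We shall prove that the three bounds
\begin{align}\label{eq:hyp}
  \|X_i\|\leq C,\qquad \hbar N\leq C,\qquad \tau\big(|\Dh X_i|\big)\leq C
\end{align}
are enough. Along a subsequence, as $\hbar\to0$, the matrices $X_i$ and
$\{X_i,X_j\}$ converge to the coordinates and to a tangent bivector of a
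rectifiable $2$-varifold, whose first variation is the limit of $-\Dh X$
(Theorem \ref{thm:rect}). If moreover $\gh^2\to1$, then the varifold has
integer multiplicities and its area is $\lim2\pi\hbar N$ (Theorem
\ref{thm:int}). Thus Allard's compactness theorem \cite{All72} holds with
surfaces replaced by matrices, under the same hypothesis of an $L^1$ bound on
the mean curvature. This bound cannot be relaxed (Example \ref{ex:sharp}).

For critical points of \eqref{eq:action} the bounds \eqref{eq:hyp} follow from
a bound on the action. Hence all such sequences subconverge to minimal surfaces
in the sense of varifolds, and the limit of $2\pi\sqrt{S}$ is the mass of the
varifold (Theorem \ref{thm:torus}). This is the geometric statement behind the
conjecture above. We also obtain a sharp asymptotic Willmore inequality, and a
bound on the topology of a smooth limit by the discrete Euler characteristic of
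\cite{AHH12}. We do not claim smooth convergence, which fails already for
classical minimal surfaces of bounded area.

The closest results that we know concern other approximations of the area,
namely the Allen--Cahn \cite{HT00} and abelian Higgs \cite{PS21} functionals.
As in these works and in \cite{AS97}, the varifold is the limit of a stress
tensor. Conserved stress tensors for matrix models appear in \cite{VR98,OO01}.
We also borrow the Gaussian weight of Huisken's monotonicity formula
\cite{Hui90} and Allard's strong constancy lemma \cite{All86,DDG18}. The
difficulty particular to matrices is that there are no points, and that
\eqref{eq:hyp} does not bound $\{X_i,X_j\}$ in operator norm. We deal with it by
means of a symbol calculus whose errors are measured only in $L^2$, and a
monotone functional which tolerates such errors. The lower density bound then
comes from the inequality $\|A\|^2\leq\Tr A^*A$, and the integers appear as
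ranks of projections.

Section \ref{sec:prel} fixes the notation. Section \ref{sec:mono} concerns a
single tuple of matrices and contains the monotonicity formula and the Sobolev
inequality. In Section \ref{sec:limit} we pass to the limit, proving
rectifiability in Section \ref{sec:rect} and integrality in Section
\ref{sec:int}. The applications are given in Section \ref{sec:qms}.

\section{Preliminaries}\label{sec:prel}

\noindent We write $\|A\|$ for the operator norm, $\|A\|_p$ for the
unnormalized Schatten norms, and $\langle A,A'\rangle=\Tr A^*A'$. Let $m\geq2$
and let $X=(X_1,\ldots,X_m)$ be hermitian $N\times N$ matrices. We set
\begin{gather*}
  B_{ij}=-i[X_i,X_j],\qquad \Lap A=\sum_k[X_k,[X_k,A]],\qquad Y_i=\Lap X_i,\\
  E=\sum_{i<j}\|B_{ij}\|_2^2=\frac12\sum_i\Tr X_iY_i,\qquad H=\sum_i\|Y_i\|_1.
\end{gather*}
The part of $E$ carried by large eigenvalues is
\begin{align*}
  t(\lambda)=\sum_{i<j}\Tr\big(B_{ij}^2\,\one(|B_{ij}|>\lambda)\big),
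\end{align*}
and errors at the length scale $r$ will be measured by the non-increasing
function
\begin{align}\label{eq:e}
  e(r)=\frac{1}{r^2}\Big(H^2+\int_0^{r^2}t(\lambda)\,d\lambda\Big)
  =\frac{H^2}{r^2}+\sum_{i<j}\Tr\min\Big(\frac{|B_{ij}|^3}{r^2},B_{ij}^2\Big).
\end{align}
The quantities $E,H,t(\lambda/r^2),e(1)$ of the tuple $X/r$ are $r^{-4}$ times
the quantities $E,rH,t(\lambda),e(r)$ of $X$. Most estimates therefore need to
be proved only for $r=1$.

For $p\in\R^m$ let $U(p)=e^{-ip\cdot X}$. Duhamel's formula gives
\begin{align}\label{eq:duh}
  [X_j,U(p)]=\sum_kp_k\int_0^1U((1-s)p)B_{jk}U(sp)\,ds,
\end{align}
and $\Omega(s)=U(s(p+q))^*U(sp)U(sq)$ satisfies
\begin{align}\label{eq:omega}
  \Omega'(s)=iU(s(p+q))^*\,[q\cdot X,U(sp)]\,U(sq).
\end{align}
For a Schwartz function $f$ and $y\in\R^m$, the Weyl calculus defines
\begin{align*}
  f_y=f(y-X)=(2\pi)^{-m}\int\hat f(p)e^{ip\cdot y}U(p)\,dp.
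\end{align*}
This is a Schwartz function of $y$, with $f_y^*=(\bar f)_y$ and
$\|f_y\|\leq\|\hat f\|_{L^1}$. For matrices depending on $y$ we put
$\tn{A_y}^2=\int\|A_y\|_2^2\,dy$. Since $U(p)$ is unitary, Plancherel's theorem
gives the exact identity
\begin{align}\label{eq:planch}
  \tn{f_yA}=\|f\|_{L^2}\|A\|_2.
\end{align}

Let us also recall some facts about varifolds (see \cite{All72,Sim83}). A
$2$-varifold $V$ is a Radon measure on the set of pairs $(x,P)$, where
$x\in\R^m$ and $P$ is an orthogonal projection of rank two. Its weight $\mu$ is
its $x$-marginal, its mass is $\mu(\R^m)$, and its first variation is
$\delta V(\xi)=\int P:\nabla\xi\,dV$. It has bounded first variation if
$\delta V$ is a finite measure, with total variation $|\delta V|$. It is
\emph{rectifiable} if $\mu=\Theta\Ha|_\Sigma$ for a countably $2$-rectifiable
set $\Sigma$ and $P$ is the projection onto $T_x\Sigma$. We then write
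$V=(\Sigma,\Theta)$, with $\Theta>0$ on $\Sigma$ and $\Theta=0$ elsewhere. It is
\emph{integral} if $\Theta$ is integer-valued, and \emph{stationary} in a
submanifold containing its support if $\delta V(\xi)=0$ for all $\xi$ tangent to
that submanifold. Balls are denoted by $\Ball_s(x)$. We use two theorems of
Allard.
\begin{itemize}
\item[(A1)] If $V$ has bounded first variation and
  $\limsup_{s\to0}s^{-2}\mu(\Ball_s(x))>0$ for $\mu$-almost every $x$, then $V$
  is rectifiable \cite[5.5]{All72}.
\item[(A2)] If $(\Sigma,\Theta)$ is stationary in a flat ball $\Ball_s(x)$, then
  its density at $x$ is at most $\mu(\Ball_s(x))/\pi s^2$. If in addition
  $\Theta\geq c>0$ $\mu$-almost everywhere, then a relatively open dense subset
  of its support in the ball is a smooth minimal surface \cite[5.1, 8.1]{All72}.
\end{itemize}

\section{A monotonicity formula for matrices}\label{sec:mono}

\noindent In this section $X$ is an arbitrary tuple of hermitian matrices.
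Constants depend only on $m$ and on the Schwartz functions involved, and never
on $N$ or $X$. We abbreviate $e=e(1)$.

\subsection{Symbol calculus}

\noindent The operator $\Lap$ is non-negative on the Hilbert space of matrices.
Each map $\exp(-s[X_k,[X_k,\cdot]])$ is a Gaussian average of unitary
conjugations. By the Lie product formula, $e^{-s\Lap}$ and $(1+\Lap)^{-1}$ are
therefore contractions in every Schatten norm, including the operator norm.
Introduce
\begin{align*}
  Q(A,A')=\langle A,\Lap(1+\Lap)^{-1}A'\rangle,\qquad Q(A)=Q(A,A)\leq\|A\|_2^2.
\end{align*}
With $W=(1+\Lap)^{-1}A$ one has $Q(A)=\|A-W\|_2^2+\sum_k\|[X_k,W]\|_2^2$, so
that
\begin{align}\label{eq:UQ}
  \|[U(p),A]\|_2\leq(2+|p|)\,Q(A)^{1/2}.
\end{align}
The Leibniz rule gives the Bochner identity
\begin{align*}
  \Lap B_{ij}=-i[Y_i,X_j]-i[X_i,Y_j]+2i\sum_k[B_{ki},B_{kj}].
\end{align*}
Since $Q(A,B_{ij})=\langle W,\Lap B_{ij}\rangle$, it follows for hermitian $A$
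that
\begin{align}\label{eq:bochner}
  |Q(A,B_{ij})|\leq\big|\Tr[X_j,W]Y_i\big|+\big|\Tr[X_i,W]Y_j\big|
  +2\sum_k\big|\Tr W[B_{ki},B_{kj}]\big|.
\end{align}

\begin{lemma}\label{lem:comm}
  For all $p,q\in\R^m$ it holds that
  \begin{align}
    \|[U(p),B_{ij}]\|_2&\leq C(1+|p|)\sqrt e,\label{eq:c1}\\
    \|(U(p)U(q)-U(p+q))B_{ij}\|_2&\leq C(1+|p||q|)\sqrt e,\label{eq:c2}\\
    \Big\|[X_j,U(p)]-\sum_kp_kU(p)B_{jk}\Big\|_2&\leq C|p|(1+|p|)\sqrt e.\label{eq:c3}
  \end{align}
\end{lemma}

\begin{proof}
  Split each commutator as $B=B'+B''$, where $B'=B\one(|B|\leq1)$. By
  \eqref{eq:e},
  \begin{align*}
    \|B'\|\leq1,\qquad\|B'\|_4^4\leq\|B'\|_3^3\leq e,\qquad\|B''\|_2^2\leq e,
    \qquad\|Y_i\|_2\leq\|Y_i\|_1\leq\sqrt e.
  \end{align*}
  Apply \eqref{eq:bochner} with $A=B_{ij}'$. The matrix $W$ obeys the same
  bounds as $B'$. The first two terms are at most $(eQ(A))^{1/2}$ each. In the
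  last term we split both commutators and use H\"older's inequality with
  exponents $(3,3,3)$, $(4,4,2)$ or $(\infty,2,2)$, according as there are zero,
  one or two factors $B''$. This bounds it by $Ce$. As
  $|Q(A,B''_{ij})|\leq(eQ(A))^{1/2}$, we obtain $Q(A)\leq3(eQ(A))^{1/2}+Ce$.
  Hence $Q(B_{ij})\leq Ce$, and \eqref{eq:UQ} gives \eqref{eq:c1}. Formula
  \eqref{eq:c3} follows from \eqref{eq:c1} and \eqref{eq:duh}.

  By \eqref{eq:duh} and \eqref{eq:omega}, $D=U(p)U(q)-U(p+q)$ is an integral,
  of total weight $1/2$, of the matrix $\sum q_kp_lB_{kl}$ multiplied on both
  sides by unitaries. Thus $D=D'+D''$ with $\|D'\|_4\leq C|p||q|e^{1/4}$ and
  $\|D''\|_2\leq C|p||q|e^{1/2}$. Now \eqref{eq:c2} follows from
  \begin{equation*}
    \|DB\|_2\leq2\|B''\|_2+\|D'\|_4\|B'\|_4+\|D''\|_2\|B'\|.\qedhere
  \end{equation*}
\end{proof}

\begin{proposition}\label{prop:calc}
  For Schwartz functions $f,h$ it holds that
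  \begin{align}
    \tn{[f_y,B_{ij}]}&\leq C\sqrt e,\label{eq:s1}\\
    \tn{(f_yh_y-(fh)_y)B_{ij}}&\leq C_m\|(1+|p|)\hat f\|_{L^1}
    \|(1+|p|)\hat h\|_{L^2}\sqrt e,\label{eq:s2}\\
    \tn{[X_j,f_y]+i\textstyle\sum_k(\partial_kf)_yB_{jk}}&\leq C\sqrt e.\label{eq:s3}
  \end{align}
\end{proposition}

\begin{proof}
  Take the Fourier transform in $y$ and apply Plancherel's theorem and Lemma
  \ref{lem:comm}. In \eqref{eq:s2} the transform is
  \begin{align*}
    (2\pi)^{-m}\int\hat f(q)\hat h(p-q)\big(U(q)U(p-q)-U(p)\big)B_{ij}\,dq,
  \end{align*}
  and one also uses Young's convolution inequality.
\end{proof}

\subsection{The stress tensor}

\noindent Let $g(z)=(2\pi)^{-m/4}e^{-|z|^2/4}$ and $g_r(z)=r^{-m/2}g(z/r)$, so
that $\int g_r^2=1$.

\begin{definition}
  With $K_y=g_r(y-X)$, the \emph{stress tensor} and the \emph{energy density} at
  scale $r$ are
  \begin{align*}
    T^r_{ij}(y)=\sum_k\Re\langle K_yB_{ki},K_yB_{kj}\rangle,\qquad
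    u^r(y)=\frac12\tr T^r(y)=\sum_{i<j}\|K_yB_{ij}\|_2^2.
  \end{align*}
\end{definition}

\noindent By \eqref{eq:planch}, $\int u^r=E$ for every $r$. An \emph{error term}
will mean a function $\kappa=a\eps+\eta$ of $y$, where $a$ is a finite sum of
norms $\|f_yB_{ij}\|_2$, with Schwartz functions $f$ depending only on $m$, and
$\eps,\eta\geq0$ satisfy
\begin{align*}
  \int\eps^2\leq Ce,\qquad\int\eta\leq CH.
\end{align*}
A finite sum of error terms is bounded by an error term, and
$\int\kappa\leq C(\sqrt{Ee}+H)$. The next result says that, up to such errors,
$T^r$ is conserved and solves the heat equation, and that $u^r$ obeys the
differential Harnack inequality of a Gaussian smoothing of a minimal surface.

\begin{proposition}\label{prop:stress}
  There is an error term $\kappa=a\eps+\eta$ such that, at $r=1$,
  \begin{gather}
    |\partial_rT-\Delta T|+|\dv T|+|\nabla\dv T|\leq\kappa,\label{eq:cons}\\
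    \frac{|\nabla u|^2}{u}\leq\partial_ru+(m-2)u+C(a\sqrt\kappa+\kappa).\label{eq:harnack}
  \end{gather}
  The quotient is understood to be zero where $u=0$.
\end{proposition}

\begin{proof}
  Write $\approx$ for equality up to a function bounded by an error term. For
  real Schwartz functions put
  $T_{ij}(f,h)=\sum_k\Re\langle f_yB_{ki},h_yB_{kj}\rangle=T_{ji}(h,f)$. If
  $\varphi$ is a real Schwartz function then $\varphi_y$ is hermitian, so two
  applications of \eqref{eq:s2} give
  $T_{ij}(\varphi f,h)\approx T_{ij}(f,\varphi h)$. For real polynomials $P,P'$
  it follows that
  \begin{align*}
    T_{ij}(Pg,P'g)\approx T_{ij}(PP'g^{3/2},g^{1/2})\approx T_{ij}(PP'g,g)
    =:T_{ij}[PP'].
  \end{align*}
  In particular $T_{ij}[P]\approx T_{ji}[P]$. Let $D_l=\partial_l-z_l$. Since
  $\partial_lg=-z_lg/2$ and $\partial_rg_r=(|z|^2-m)g/2$ at $r=1$,
  differentiation of $T=T(g,g)$ gives
  \begin{align*}
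    \partial_lT\approx-T[z_l],\qquad\partial_l\partial_nT\approx T[D_lD_n1],\qquad
    \partial_rT\approx T[|z|^2-m]\approx\Delta T.
  \end{align*}
  Next, $Y_i=i\sum_k[X_k,B_{ki}]$ implies
  \begin{align*}
    \Tr(Y_if_yh_y)=-i\sum_k\Tr\big(h_yB_{ki}[X_k,f_y]+B_{ki}f_y[X_k,h_y]\big).
  \end{align*}
  Diagonalizing $Y_i$ and using \eqref{eq:planch}, one sees that the left side
  has $L^1$ norm at most $C\|Y_i\|_1$. On the right we insert \eqref{eq:s3} in
  the second term, and its adjoint in the first, since $[X_k,f_y]$ is
  anti-hermitian. The result is
  $\sum_j\big(T_{ij}(h,\partial_jf)+T_{ij}(f,\partial_jh)\big)\approx0$. For
  $f=Pg$ and $h=g$ this reads
  \begin{align}\label{eq:TD}
    \sum_jT_{ij}[D_jP]\approx0.
  \end{align}
  The choices $P=1$ and $P=D_l1$ complete the proof of \eqref{eq:cons}.

  Regard $B=\sum_{i<j}B_{ij}\,dz_i\wedge dz_j$ as a matrix-valued two-form, so
  that $u=\|g_yB\|_2^2$, and set $\zeta=\sum_ldz_l\wedge(z_lg)_yB$. The
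  anticommutation relation of exterior and interior products gives
  \begin{align*}
    \Re\langle dz_l\wedge f_yB,dz_n\wedge h_yB\rangle
    =\tfrac12\delta_{ln}\tr T(f,h)-T_{nl}(f,h).
  \end{align*}
  From \eqref{eq:TD} with $P=1$ we have $\sum_jT_{ij}[z_j]\approx0$. With
  $P=z_i$, summed over $i$, we have $\sum_{i,j}T_{ij}[z_iz_j]\approx2u$. Therefore
  \begin{align}\label{eq:zeta}
    \|\zeta\|_2^2\approx\tfrac12\tr T[|z|^2]-2u\approx\partial_ru+(m-2)u,
  \end{align}
  and $\Re\langle dz_i\wedge g_yB,\zeta\rangle\approx\frac12\tr T[z_i]
  \approx-\partial_iu$. Put $q=|\nabla u|/\sqrt u$. The last relation shows that
  \begin{align}\label{eq:q1}
    q\leq\|\zeta\|_2+\kappa/\sqrt u
  \end{align}
  for an error term $\kappa$. On the other hand,
  $\partial_lu=-\Re\langle(z_lg)_yB,g_yB\rangle$ gives
  \begin{align*}
    q^2\leq\sum_l\|(z_lg)_yB\|_2^2\approx\Re\langle(|z|^2g)_yB,g_yB\rangle.
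  \end{align*}
  After enlarging $a$ and $\kappa$, we thus have $q\leq a$ and
  $q^2\leq a\sqrt u+\kappa$. Where $u\leq\kappa$ this gives
  $q^2\leq a\sqrt\kappa+\kappa$. Where $u>\kappa$, \eqref{eq:q1} gives
  $q^2-\|\zeta\|_2^2\leq2q(q-\|\zeta\|_2)\leq2a\sqrt\kappa$. In both cases
  \eqref{eq:harnack} follows from \eqref{eq:zeta}.
\end{proof}

\subsection{Monotonicity and the uncertainty principle}

\noindent The function $r^{m-2}u^r$ is the energy per unit area at scale $r$.
Since the errors above are controlled only in the mean, we do not follow this
density at a fixed point. Instead we measure how much energy lies where the
density exceeds a threshold $\theta>0$, by setting
\begin{align*}
  \Phi_\theta(r)=\int u^r\,\psi_\theta(r^{m-2}u^r)\,dy,\qquad
  \psi_\theta(v)=\frac{v}{v+\theta}.
\end{align*}
Note that $\Phi_\theta(r)$ is $r^4$ times the functional $\Phi_{\theta/r^2}(1)$
of $X/r$.

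\begin{theorem}\label{thm:mono}
  For all $\theta>0$ and $0<r\leq R$ it holds that
  \begin{align*}
    \Phi_\theta(r)^{1/4}\leq\Phi_\theta(R)^{1/4}+C(RH)^{1/4}
    +C\sum_{k\geq0}e(2^kr)^{1/4}.
  \end{align*}
\end{theorem}

\begin{proof}
  We first work at $r=1$ and drop the subscript $\theta$. Since
  $0\leq v\psi'(v)\leq\psi(v)\leq1$, Proposition \ref{prop:stress} gives
  \begin{align*}
    \Phi'&=\int\psi(u)\partial_ru+u\psi'(u)\big(\partial_ru+(m-2)u\big)\\
    &\geq\int\big(\psi(u)\Delta u+\psi'(u)|\nabla u|^2\big)
    -C\int\psi(u)(a\sqrt\kappa+\kappa),
  \end{align*}
  and the first integral on the last line vanishes. Let us show that
  \begin{align}\label{eq:weighted}
    \int\psi(u)a^2\leq C(\Phi+e).
  \end{align}
  A Schwartz function can be written as $f=\int f^z\,g(\cdot+z)\,dz$, with
  $f^z=fg(\cdot+z)$. The number $w(z)=\|(1+|p|)\widehat{f^z}\|_{L^1}$ decreases
  rapidly in $z$ and bounds $\|(f^z)_y\|$. By \eqref{eq:s2},
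  \begin{align*}
    \|f_yB_{ij}\|_2\leq\int w(z)\,u(y+z)^{1/2}dz+\eps'(y),\qquad\int\eps'^2\leq Ce.
  \end{align*}
  As $\psi$ is increasing, $\psi(v)v'\leq\psi(v)v+\psi(v')v'$, and so
  $\int\psi(u(y))u(y+z)\,dy\leq2\Phi$ for every $z$. This proves
  \eqref{eq:weighted}.

  Put $\tilde e(r)=e(r)+rH$. By \eqref{eq:weighted} and the Cauchy--Schwarz
  inequality, $\int\psi(u)\kappa\leq C(\Phi+\tilde e)^{1/2}\tilde e^{1/2}$, and
  then $\int\psi(u)a\sqrt\kappa\leq C(\Phi+\tilde e)^{3/4}\tilde e^{1/4}$. After
  scaling we conclude that, for every $r$,
  \begin{align*}
    r\Phi'(r)\geq-C\big(\Phi(r)+\tilde e(r)\big)^{3/4}\tilde e(r)^{1/4}.
  \end{align*}
  On $[r,2r]$ one has $\tilde e\leq2\tilde e(r)$. Integrating the derivative of
  $(\Phi(\cdot)+2\tilde e(r))^{1/4}$ gives
  $\Phi(r)^{1/4}\leq\Phi(r')^{1/4}+C\tilde e(r)^{1/4}$ for $r\leq r'\leq2r$. The
  theorem follows by summing over dyadic scales.
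\end{proof}

\noindent The following lower bound is a form of the uncertainty principle: a
commutator of size $\lambda$ cannot be spread out thinly, because it occupies at
least one state.

\begin{proposition}\label{prop:unc}
  Let $\lambda,r>0$, $0<\sigma<1$ and $\theta=\sigma^3\lambda^2/r^2$. Then
  \begin{align*}
    \Phi_\theta(r)\geq(1-C\sigma)\,t(\lambda)-C\sigma^{-1}e(r).
  \end{align*}
\end{proposition}

\begin{proof}
  Take $r=1$, write $t=t(\lambda)$, and let $G=\{y:u(y)\leq\sigma^2\lambda^2\}$.
  For a commutator $B=B_{ij}$ put
  \begin{align*}
    P=\one(|B|>\lambda),\qquad P'=\one(|B|>\lambda/2),\qquad b=b_{ij}=BP,
  \end{align*}
  and let $h=g^{1/2}$. For $y\in G$ we have
  $\|g_yB\|\leq\|g_yB\|_2\leq\sigma\lambda$, and hence $\|g_yP'\|\leq2\sigma$.
  Comparing entries in an eigenbasis of $B$ shows that
  $\|(1-P')h_yb\|_2\leq2\|[h_y,B]\|_2$. Thus, on $G$,
  \begin{align*}
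    \|g_yh_yb\|_2\leq2\sigma\|h_yb\|_2+C\|[h_y,B]\|_2.
  \end{align*}
  By \eqref{eq:s2} and \eqref{eq:planch}, the three functions
  \begin{align*}
    \|g_yb\|_2^2,\qquad\langle g_yb,h_y^2b\rangle=\langle h_yg_yb,h_yb\rangle,
    \qquad\langle g_yh_yb,h_yb\rangle
  \end{align*}
  differ by at most $C\sqrt{te}$ in $L^1$. Together with \eqref{eq:s1} this gives
  $\int_G\|g_yb\|_2^2\leq C\sigma t+C\sqrt{te}$. Outside $G$ one has
  $\psi_\theta(u)\geq1-\sigma$. Moreover $u\geq\sum_{i<j}\|g_yb_{ij}\|_2^2$, and
  this sum has integral $t$. Hence
  $\Phi_\theta\geq(1-\sigma)(t-C\sigma t-C\sqrt{te})$, which implies the claim.
\end{proof}

\noindent Combining the two results, we obtain a matrix inequality of
Michael--Simon type \cite{MS73}.

\begin{theorem}\label{thm:sobolev}
  For all hermitian matrices $X_1,\ldots,X_m$ and all $\lambda>0$,
  \begin{align*}
    t(\lambda)\leq C(HE)^{2/3}\lambda^{-1/3},
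  \end{align*}
  where $C$ depends only on $m$.
\end{theorem}

\begin{proof}
  We may assume $E>0$, and then $H>0$. The number
  $M=\sup_\lambda\lambda^{1/3}t(\lambda)$ is finite, and
  $e(r)\leq H^2r^{-2}+\frac32Mr^{-2/3}$. Fix $\sigma$ with $C\sigma\leq1/2$ in
  Proposition \ref{prop:unc}, and take $r=\ell\sqrt\lambda$ with $\ell\geq1$, so
  that $\theta=\sigma^3\lambda/\ell^2$. Since $R^{m-2}u^R\leq CE/R^2$, one has
  $\Phi_\theta(R)\leq CE^2/(\theta R^2)$. Therefore, for every $R>0$,
  \begin{align*}
    t(\lambda)\leq C\big(\Phi_\theta(r)+e(r)\big)
    \leq C\Big(\frac{E^2}{\theta R^2}+RH+\frac{H^2}{r^2}+Mr^{-2/3}\Big).
  \end{align*}
  Here we used Theorem \ref{thm:mono} if $R\geq r$, and the bound on
  $\Phi_\theta(r)$ itself if $R<r$. Choosing $R^3=E^2/(\theta H)$ gives
  \begin{align*}
    \lambda^{1/3}t(\lambda)\leq C(\ell HE)^{2/3}+CH^2\lambda^{-2/3}+C\ell^{-2/3}M.
  \end{align*}
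  For $\lambda\geq H^2/E$ the middle term is at most $C(HE)^{2/3}$. For smaller
  $\lambda$ one has $\lambda^{1/3}t(\lambda)\leq(HE)^{2/3}$, because $t\leq E$.
  Now take the supremum over $\lambda$ and choose $\ell$ with
  $C\ell^{-2/3}\leq1/2$.
\end{proof}

\section{The classical limit}\label{sec:limit}

\noindent We now consider a sequence of tuples $X^\alpha$ of size $N_\alpha$ and
positive numbers $\hbar_\alpha\to0$, and usually suppress the index $\alpha$. In
the notation of the introduction,
\begin{align*}
  \Fh_{ij}:=\{X_i,X_j\}=B_{ij}/\hbar,\qquad\Dh X_i=-Y_i/\hbar^2.
\end{align*}
We write $\langle A,A'\rangle_\tau=\tau(A^*A')$ and $\|A\|_\tau^2=\tau(A^*A)$.

\begin{definition}
  The sequence has \emph{bounded first variation} if \eqref{eq:hyp} holds with
  $C$ independent of $\alpha$. It \emph{converges} to a finite measure $\nu$ on
  $\R^m\times\Lambda^2\R^m$, with coordinates $x_i,F_{ij}$, if
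  \begin{align*}
    \tau\big(w(X,\Fh)\big)\to\int w(x,F)\,d\nu
  \end{align*}
  whenever $w$ is a word in $X_i,\Fh_{ij}$ with at most two letters $\Fh$, or a
  product, in any order, of bounded Lipschitz functions of the individual
  matrices $X_i,\Fh_{ij}$.
\end{definition}

\noindent The embedding coordinates in a $C^2$-convergent matrix regularization,
as defined in \cite{AHH12}, have bounded first variation. In this section we fix
an arbitrary sequence of bounded first variation, and constants may depend on
it. Then $H\leq C\hbar$ and $E\leq CH\leq C\hbar$. Theorem \ref{thm:sobolev}
gives
\begin{gather}
  \tau\big(\Fh_{ij}^2\one(|\Fh_{ij}|>\lambda)\big)\leq C\lambda^{-1/3},\label{eq:equi}\\
  e(r)\leq C\hbar\,(\sqrt\hbar/r)^{2/3}\quad\text{for }r\geq\sqrt\hbar.\label{eq:er}
\end{gather}
By a diagonal argument, using \eqref{eq:equi}, we pass to a subsequence along
which all the traces in the definition converge.

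It is convenient to take further limits along a free ultrafilter $\omega$. The
bounded matrix sequences, modulo those with $\lim_\omega\|A\|_\tau=0$, form a von
Neumann algebra $\M$ with a finite trace, again denoted by $\tau$ (see
\cite[Appendix A]{SS08}). Finite families of orthogonal projections in $\M$ are
represented by orthogonal projections. The elements of $L^2(\M)$ are represented
by the sequences that can be approximated in $\lim_\omega\|\cdot\|_\tau$ by
bounded ones, and this is compatible with Lipschitz functions of a hermitian
element. The sequences $X_i$ define elements $x_i\in\M$ and, by \eqref{eq:equi},
the sequences $\Fh_{ij}$ define self-adjoint elements $F_{ij}\in L^2(\M)$. We put
$|F|^2=\sum_{i<j}F_{ij}^2$.

Since $\|B_{ij}\|\leq\sqrt E\to0$, the $X_i$ commute already in the \emph{norm
quotient}, the $C^*$-algebra of bounded sequences modulo those tending to zero in
operator norm. Their joint spectrum there is a compact subset of $\R^m$. In
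particular the $x_i$ commute in $\M$.

\subsection{Rectifiability}\label{sec:rect}

\begin{theorem}\label{thm:rect}
  Every sequence of bounded first variation has a subsequence converging to a
  measure $\nu$. Moreover, there is a compactly supported rectifiable $2$-varifold
  $V=(\Sigma,\Theta)$, possibly zero, with the following properties.
  \begin{enumerate}
  \item For every continuous $\varphi$,
    $\int\varphi(x)|F|^2d\nu=\int_\Sigma\varphi\,\Theta\,d\Ha$.
  \item For $\nu$-almost every $(x,F)$ with $F\neq0$, the bivector $F$ is simple
    and spans $T_x\Sigma$.
  \item $V$ has bounded first variation, and for every polynomial vector field
    $\xi$, with any ordering of the factors,
    \begin{align*}
      \delta V(\xi)=-\lim\sum_i\tau\big(\xi_i(X)\Dh X_i\big).
    \end{align*}
  \end{enumerate}
\end{theorem}

\begin{proof}
  By \eqref{eq:c1} and \eqref{eq:er},
  $\|[U(p),\Fh_{ij}]\|_\tau^2\leq C(1+|p|)^2e(1)/\hbar\to0$. Hence the $F_{ij}$
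  commute with all bounded Borel functions of $x$. Define measures on $\R^m$ by
  \begin{align*}
    \int\varphi\,d\Ts_{ij}=\sum_k\Re\tau\big(F_{ki}\varphi(x)F_{kj}\big),
    \qquad\mu=\tfrac12\tr\Ts.
  \end{align*}
  Antisymmetry of $F$ gives $0\leq\Ts_{11}\leq\mu$, in every orthonormal frame.
  The density $d\Ts/d\mu$ is therefore a symmetric matrix of trace two with
  eigenvalues in $[0,1]$. Such a matrix is a convex combination of projections of
  rank two. Making a measurable choice of such combinations, we obtain a varifold
  $V$ with weight $\mu$ and $\delta V(\xi)=\int\nabla\xi:d\Ts$.

  For polynomial $\xi$, the Leibniz rule gives
  \begin{align*}
    -\sum_i\tau\big(\xi_i(X)\Dh X_i\big)
    =\sum_{i,k}\tau\big(\{X_k,\xi_i(X)\}\Fh_{ki}\big)\to\int\nabla\xi:d\Ts.
  \end{align*}
  The left side is at most $C\max_i\|\xi_i(X)\|$ in absolute value. In the limit
  this is bounded by $C\sup|\xi|$ over the joint spectrum of $X$ in the norm
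  quotient. Polynomials are $C^1$-dense on a cube, so $V$ has bounded first
  variation and (3) holds.

  Let us verify the density hypothesis of (A1). Put $S^r=(2\pi/\hbar)T^r$. For
  fixed $R$ the functions $S^R$ are uniformly Lipschitz and converge pointwise to
  $g_R^2*\Ts$. They are non-negative matrices, and the integrals of their traces
  converge to that of the limit. Consequently
  \begin{align}\label{eq:SR}
    \lim_\omega\|S^R-g_R^2*\Ts\|_{L^1}=0.
  \end{align}
  Fix $\ell\geq1$ and small $\lambda,\sigma>0$. Apply Proposition \ref{prop:unc}
  at the level $\lambda\hbar$ and the scale $r=\ell\sqrt\hbar$, and then Theorem
  \ref{thm:mono} from $r$ to $R$. We have
  $(2\pi/\hbar)t(\lambda\hbar)\geq\tau(\gh^2)-C\lambda^2$, because $\hbar N\leq C$.
  The rescaled threshold $\theta'=2\pi\theta/\hbar=2\pi\sigma^3\lambda^2/\ell^2$
  does not depend on $\alpha$. By \eqref{eq:er} and \eqref{eq:SR} we obtain
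  \begin{align}\label{eq:dens}
    \big(\mu(\R^m)-C(\sigma+\lambda^2+\sigma^{-1}\ell^{-2/3})\big)_+^{1/4}
    \leq I(R)^{1/4}+CR^{1/4}+C\ell^{-1/6},
  \end{align}
  where
  \begin{align*}
    I(R)=\iint g(z)^2\,\psi_{\theta'}\big(R^{m-2}(g_R^2*\mu)(x+Rz)\big)\,dz\,d\mu(x).
  \end{align*}
  Let $G$ be the set of $x$ with $\mu(\Ball_s(x))=o(s^2)$ as $s\to0$. For $x\in G$
  and any $z$, the argument of $\psi_{\theta'}$ tends to zero with $R$. Thus
  $\limsup_{R\to0}I(R)\leq\mu(\R^m\setminus G)$. Letting first $R\to0$, then
  $\ell\to\infty$, and finally $\sigma,\lambda\to0$ in \eqref{eq:dens}, we get
  $\mu(G)=0$. By (A1), $V=(\Sigma,\Theta)$ is rectifiable and $\Ts=P\mu$, where
  $P(x)$ is the projection onto $T_x\Sigma$.

  It remains to construct $\nu$. Let $\beta(x)$ be a Borel choice of unit tangent
  bivector, and put $P=0$, $\beta=0$ outside $\Sigma$. Then
  \begin{align*}
    \sum_{i,k}\Big\|F_{ik}-\sum_jP_{ij}(x)F_{jk}\Big\|_\tau^2=\int(1-P):d\Ts=0.
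  \end{align*}
  By antisymmetry,
  $F_{ij}=\sum_{k,l}P_{ik}P_{jl}F_{kl}=\beta_{ij}(x)\sum_{k<l}\beta_{kl}(x)F_{kl}$.
  The last sum is a single self-adjoint element commuting with $x$. Hence $x$ and
  $F$ generate a commutative von Neumann algebra $\A\subset\M$. Their joint
  distribution $\nu$ with respect to $\tau$ is the required limit, and it
  satisfies (1) and (2).
\end{proof}

\noindent We call $V$ the \emph{limit varifold}, and identify $\A$ with
$L^\infty(\nu)$.

\subsection{The Weyl relations}

\noindent Once the commutators are known to commute in the limit, the Bochner
identity shows that the matrices are flat at the scale $\sqrt\hbar$. For a
bounded sequence $k=(k_\alpha)$ in $\R^m$, let $\Ut(k)\in\M$ be the class of
$U(k_\alpha/\sqrt\hbar)$. Put $F(k,l)=\sum_{i,j}k_il_jF_{ij}$, where $k,l$ stand
for their limits along $\omega$.

\begin{proposition}\label{prop:weyl}
  The unitaries $\Ut(k)$ commute with $\A$, and
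  \begin{align*}
    \Ut(k)\Ut(l)=e^{-iF(k,l)/2}\,\Ut(k+l).
  \end{align*}
\end{proposition}

\begin{proof}
  The commutators of the tuple $X/\sqrt\hbar$ are the $\Fh_{ij}$. Let $\tilde Q$
  be $2\pi\hbar$ times the form $Q$ of this tuple. Fix $\lambda$ and put
  $A=\Fh_{ij}\one(|\Fh_{ij}|\leq\lambda)$ and $W=(1+\Lap/\hbar)^{-1}A$, so that
  $\|W\|\leq\lambda$. By \eqref{eq:bochner} and $H\leq C\hbar$,
  \begin{align*}
    |\tilde Q(A,\Fh_{ij})|\leq C\max_n\|[X_n,W]\|
    +2\sum_n\big|\tau(W[\Fh_{ni},\Fh_{nj}])\big|.
  \end{align*}
  The last term tends to zero because the $F_{ij}$ commute. For the first, note
  that $\|\Lap W\|=\hbar\|A-W\|\to0$. In the norm quotient we thus have
  $W=e^{-s\Lap}W$ for all $s>0$. There the $X_n$ commute, so $e^{-s\Lap}W$ is the
  average of $U(p)^*WU(p)$ against a Gaussian of variance $2s$. An integration by
  parts in $p$ gives $\|[X_n,W]\|\leq C\lambda/\sqrt s$ in the quotient, and hence
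  $\|[X_n,W]\|\to0$.

  By \eqref{eq:equi}, $|\tilde Q(\Fh_{ij}-A,\Fh_{ij})|\leq C\lambda^{-1/6}$. As
  $\lambda$ is arbitrary, $\lim_\omega\tilde Q(\Fh_{ij})=0$. By \eqref{eq:UQ},
  $\|[U(k/\sqrt\hbar),\Fh_{ij}]\|_\tau$ tends to zero along $\omega$, uniformly
  for bounded $k$. By \eqref{eq:duh},
  $\|[U(k/\sqrt\hbar),X_j]\|_\tau\leq C|k|\sqrt\hbar$. This proves the first
  statement.

  Now insert \eqref{eq:duh} in \eqref{eq:omega}, with $p=k/\sqrt\hbar$ and
  $q=l/\sqrt\hbar$, and move the commutator to the left. This gives
  $\|\Omega'(s)+is\Fh(k,l)\Omega(s)\|_\tau\to0$, uniformly for $0\leq s\leq1$.
  Integrating the derivative of $e^{is^2\Fh(k,l)/2}\Omega(s)$ proves the second
  statement.
\end{proof}

\noindent Since $k$ and $l$ may depend on $\alpha$, these relations hold for
representing matrices with errors that tend to zero uniformly on compact sets of
$k,l$. They can therefore be integrated against Schwartz functions.

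We use them to count the sheets lying over a plane. Write $y=(y',y'')$ and
$X=(X',X'')$ according to $\R^m=\R^2\times\R^{m-2}$. Let $r=\ell\sqrt\hbar$, and
let $K'_{y'}$ and $K''_{y''}$ be defined as $K_y$, but for the tuples $X'$ and
$X''$ (with $K''=1$ if $m=2$). For a sequence representing $A\in L^2(\M)$ set
\begin{align*}
  d_A(y')=\|K'_{y'}A\|_\tau^2.
\end{align*}
This function depends on $\ell$ and $\alpha$. By \eqref{eq:planch},
\begin{align}\label{eq:dA}
  \int d_A=\|A\|_\tau^2,\qquad
  \|d_A-d_{A'}\|_{L^1}\leq\|A-A'\|_\tau\big(\|A\|_\tau+\|A'\|_\tau\big).
\end{align}

\begin{lemma}\label{lem:count}
  Let $\ell\geq1$, $\eps>0$, and let $J\subset\R\setminus\{0\}$ be compact. There
  is $\delta>0$ with the following property. If $c\in J$ and $P\in\A$ is a
  projection with $\|(F_{12}-c)P\|\leq\delta$, then there are functions
  $n=n_\alpha:\R^2\to\{0,1,2,\ldots\}$ such that
  \begin{align*}
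    \lim_\omega\big\||c|d_P-n\big\|_{L^1}\leq\eps\,\tau(P).
  \end{align*}
\end{lemma}

\begin{proof}
  Represent $P$ by projections. For a complex Schwartz function $f$ on $\R^2$ let
  $[f]=f((y'-X')/\sqrt\hbar)P$, a matrix-valued function of $y'$. It is bounded
  in operator norm, and $\tn{[f]}^2=\|f\|_{L^2}^2\tau(P)/2\pi$. Moreover
  $d_P=2\pi\|[f_0]\|_2^2$, where $f_0$ is a Gaussian of $L^2$ norm one which
  depends only on $\ell$.

  Let $\star$ be the Moyal product with parameter $c$, that is,
  \begin{align*}
    \widehat{f\star h}(k)=(2\pi)^{-2}\int\hat f(l)\hat h(k-l)
    e^{-ic(l_1k_2-l_2k_1)/2}\,dl.
  \end{align*}
  By Proposition \ref{prop:weyl} and Plancherel's theorem,
  \begin{align}\label{eq:hom}
    \lim_\omega\tn{[f]^*-[\bar f]}=0,\qquad
    \lim_\omega\tn{[f][h]-[f\star h]}\leq C\delta\,\tau(P)^{1/2}.
  \end{align}
  The Weyl symbols of the matrix units of the Hermite basis are Schwartz functions
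  $e_{pq}$, $p,q\geq0$, which form an orthogonal basis of $L^2(\R^2)$ and satisfy
  \cite[Chapters 1 and 2]{Fol89}
  \begin{align*}
    e_{pq}\star e_{p'q'}=\delta_{qp'}e_{pq'},\qquad\bar e_{pq}=e_{qp},\qquad
    \|e_{pq}\|_{L^2}^2=2\pi|c|.
  \end{align*}
  Write $\simeq$ for equality of functions of $y'$ up to $C\delta\tau(P)$ in
  $\lim_\omega\|\cdot\|_{L^1}$. By the Cauchy--Schwarz inequality, \eqref{eq:hom}
  may be used inside a trace whenever at least one further factor $[f]$ is
  present. Thus
  \begin{align*}
    \Tr[e_{pq}]^*[e_{p'q'}]&\simeq\Tr[e_{qp}][e_{p'0}][e_{00}][e_{0q'}]\\
    &=\Tr[e_{0q'}][e_{qp}][e_{p'0}][e_{00}]\simeq\delta_{pp'}\delta_{qq'}\Tr\Pi^2,
  \end{align*}
  where $\Pi$ is the hermitian part of $[e_{00}]$. Let $n(y')$ be the number of
  eigenvalues of $\Pi$ greater than $1/2$. For real $s$ one has
  $|s^2-\one(s>1/2)|\leq6|s||s^2-s|$, and hence
  $|\Tr\Pi^2-n|\leq6\|\Pi\|_2\|\Pi^2-\Pi\|_2$. By \eqref{eq:hom},
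  $\Tr\Pi^2\simeq n$.

  It follows that $2\pi|c|\,\|[f]\|_2^2\simeq n$ for every finite combination $f$
  of the $e_{pq}$ with $\|f\|_{L^2}=1$. We now approximate $f_0$ in $L^2$ by such
  a combination, and afterwards choose $\delta$. Both choices can be made
  uniformly for $c\in J$, since the $e_{pq}$ are dilates by $\sqrt{|c|}$ of those
  for $c=\pm1$.
\end{proof}

\subsection{Integrality}\label{sec:int}

\noindent A weak limit of integer-valued functions need not be integer-valued, so
we have to show that the projected densities converge strongly. For this we use a
version of the strong constancy lemma \cite{All86,DDG18}, whose short proof we
recall. Discs about the origin of $\R^2$ are denoted by $\Disc_s$.

\begin{lemma}\label{lem:allard}
  Let $v_n\geq0$ be supported in $\Disc_2$ and bounded in $L^1$. Assume that
  $\eps_n\to0$ and
  \begin{align*}
    \Big|\int v_n\dv\varphi\Big|\leq C\|\varphi\|_\infty+\eps_n\|\nabla\varphi\|_\infty
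  \end{align*}
  for all $\varphi\in C_c^\infty(\R^2,\R^2)$. Then $(v_n)$ is precompact in $L^1$.
\end{lemma}

\begin{proof}
  By the Hahn--Banach theorem $\nabla v_n=h_n+\dv G_n$, where $h_n$ and $G_n$ are
  measures of total variation at most $C$ and $C\eps_n$. After a mollification,
  which changes $v_n$ by $o(1)$ in $L^1$, we may assume that they are smooth
  functions and that $v_n$ is supported in $\Disc_3$. Let $\phi_s\geq0$ be a radial
  mollifier supported in $\Disc_s$, $s<1$, and let $\Gamma(w)=w/(2\pi|w|^2)$. Then
  $\Gamma_s=\Gamma-\phi_s*\Gamma$ is supported in $\Disc_s$, has $L^1$ norm at most
  $Cs$, and
  \begin{align*}
    v_n-\phi_s*v_n=\Gamma_s*h_n+\Gamma_s*\dv G_n.
  \end{align*}
  The last term consists of second order Riesz transforms of $G_n-\phi_s*G_n$, so
  it tends to zero in measure by the weak $(1,1)$ inequality. The negative part of
  the left side is at most $\phi_s*v_n\leq C_s\one_{\Disc_4}$. Its integral is
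  therefore at most $Cs+o(1)$. Since the left side has integral zero,
  $\limsup_n\|v_n-\phi_s*v_n\|_{L^1}\leq Cs$. For each $s$ the sequence
  $\phi_s*v_n$ is precompact, and the lemma follows.
\end{proof}

\noindent Let us call $x_0\in\Sigma$ \emph{good} if $\mu$ has an approximate
tangent plane at $x_0$ with multiplicity $\theta_0=\Theta(x_0)$, if $x_0$ is a
$\mu$-Lebesgue point of the tangent projection, and if
$|\delta V|(\Ball_s(x_0))=O(s^2)$. Almost every point is good. Our hypotheses are
invariant under rigid motions, so we may assume that $x_0=0$ and that the tangent
plane is $\R^2\times\{0\}$. Then, with $\Ball_s=\Ball_s(0)$,
\begin{align}\label{eq:tilt}
  \int_{x\in\Ball_s}(|F|^2-F_{12}^2)\,d\nu\leq\sum_{k\geq3}\Ts_{kk}(\Ball_s)=o(s^2).
\end{align}

\begin{proposition}\label{prop:strong}
  Let the origin be a good point as above, let $A_s=\one_{\Ball_s}(x)F_{12}$, and
  let $\eps>0$. For every sufficiently small $s$ there is $\ell\geq1$ such that
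  \begin{align*}
    \lim_\omega\|d_{A_s}-\theta_0\one_{\Disc_s}\|_{L^1}\leq\eps s^2.
  \end{align*}
\end{proposition}

\begin{proof}
  We write $o_\ell$ for quantities whose limit along $\omega$ tends to zero as
  $\ell\to\infty$, with $s$ fixed.

  \emph{The first variation at the scale $\ell\sqrt\hbar$.} Rescaling
  \eqref{eq:cons} and using \eqref{eq:er}, we find for all $r\geq\sqrt\hbar$ that
  \begin{align*}
    \|r\partial_rS^r-r^2\Delta S^r\|_{L^1}+r^2\|\nabla\dv S^r\|_{L^1}
    \leq C\big((\sqrt\hbar/r)^{1/3}+r\big).
  \end{align*}
  For $\xi\in C_c^\infty(\R^m,\R^m)$ one has
  $\int\Delta S^r:\nabla\xi=\int\nabla\dv S^r:\nabla\xi$. Hence
  $|r\partial_r\int S^r:\nabla\xi|$ is bounded by the right side above times
  $\|\nabla\xi\|_\infty$. Integrate from $r=\ell\sqrt\hbar$ to $R=1/\ell$ and use
  \eqref{eq:SR}. With $r=\ell\sqrt\hbar$ from now on, this gives, uniformly in
  $\xi$,
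  \begin{align}\label{eq:micro}
    \Big|\int S^r:\nabla\xi\Big|\leq\int|\xi|\,\big(g_{1/\ell}^2*|\delta V|\big)\,dy
    +o_\ell\|\nabla\xi\|_\infty.
  \end{align}

  \emph{Localization and projection.} For $A\in L^2(\M)$ and
  $\chi\in C_c^\infty(\R^m)$ we claim that
  \begin{align}\label{eq:loc}
    \int\|\chi(y)K_yA-K_y\chi(x)A\|_\tau^2\,dy
    +\int\|K_yA-K''_{y''}K'_{y'}A\|_\tau^2\,dy=o_\ell.
  \end{align}
  By \eqref{eq:planch} we may assume that $A$ is bounded. The Fourier transforms
  of $e^{iq\cdot y}K_y$ and $K_yU(-q)$ are
  \begin{align*}
    r^{m/2}\hat g(r(p-q))U(p-q)\qquad\text{and}\qquad r^{m/2}\hat g(rp)U(p)U(-q).
  \end{align*}
  Here $rq\to0$, and $\|U(p)U(-q)-U(p-q)\|_\tau\leq C\hbar|p||q|$ by
  \eqref{eq:omega}. The difference thus tends to zero in $L^2(dp)$, locally
  uniformly in $q$. Integration against $\hat\chi(q)$ takes care of the first
  term. By Proposition \ref{prop:weyl}, the limit of the second term is
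  \begin{align*}
    (2\pi)^{-m}\int|\hat g(k)|^2\,
    \big\|(1-e^{-iF(k'',k')/2\ell^2})A\big\|_\tau^2\,dk,
  \end{align*}
  which tends to zero by dominated convergence. This proves \eqref{eq:loc}. In
  particular $\int\chi S^r\,dy=\int\chi\,d\Ts+o_\ell$.

  \emph{The blow-up.} Fix $\chi\in C_c^\infty(\Ball_2)$ with $0\leq\chi\leq1$, and
  put $\chi_s=\chi(x/s)\in\A$. For $a,b\in\{1,2\}$ and $w\in\R^2$ let
  \begin{align*}
    v_{ab}(w)=\int\chi(w,y''/s)^2S^r_{ab}(sw,y'')\,dy''.
  \end{align*}
  Apply \eqref{eq:micro} to $\xi(y)=s\chi(y/s)^2\varphi(y'/s)$, where
  $\varphi\in C_c^\infty(\R^2,\R^2)$. Both $\mu(\Ball_{3s})$ and
  $|\delta V|(\Ball_{3s})$ are $O(s^2)$, and
  $\int_{\Ball_{2s}}|S^r|\leq C\mu(\Ball_{3s})+o_\ell$. After division by $s^2$ we
  obtain
  \begin{align}\label{eq:vab}
    \Big|\sum_{a,b}\int v_{ab}\,\partial_b\varphi_a\Big|
    \leq(C+o_\ell)\|\varphi\|_\infty+o_\ell\|\nabla\varphi\|_\infty,
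  \end{align}
  with $C$ independent of $s$. By \eqref{eq:loc}, and by \eqref{eq:planch} in the
  variable $y''$, $v_{ab}$ is within $o_\ell$ in $L^1$ of
  \begin{align*}
    \sum_k\Re\langle K'_{sw}\chi_sF_{ka},K'_{sw}\chi_sF_{kb}\rangle_\tau.
  \end{align*}
  The terms with $k\leq2$ add up to $\delta_{ab}\,d_{\chi_sF_{12}}(sw)$. By
  \eqref{eq:tilt}, the limit of the $L^1$ norm of the other terms tends to zero
  with $s$.

  Let $s_n\to0$ be any sequence. Choose $\ell_n$ large, and then any $\alpha_n$ in
  a suitable set belonging to $\omega$, so that all the errors above tend to zero.
  Then $v_{ab}-\delta_{ab}v_{11}\to0$ in $L^1$, and by \eqref{eq:vab} Lemma
  \ref{lem:allard} applies to $v_{11}$. For smooth $\phi$,
  \begin{align*}
    \int\phi\,v_{11}=s^{-2}\int\phi(x'/s)\chi(x/s)^2d\Ts_{11}+o_\ell.
  \end{align*}
  Including a countable dense set of $\phi$ in the choice of $\ell_n,\alpha_n$, we
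  see that the only possible limit of $v_{11}$ is $\theta_0\chi(\cdot,0)^2$. Thus,
  with $s=s_n$ and $\ell=\ell_n$,
  \begin{align*}
    \lim_\omega\big\|d_{\chi_sF_{12}}(s\,\cdot)-\theta_0\chi(\cdot,0)^2\big\|_{L^1}\to0
    \qquad(n\to\infty).
  \end{align*}
  Finally take $\chi=1$ on $\Ball_1$, with support in $\Ball_{1+\delta}$. Then
  $\limsup_{s\to0}s^{-2}\|\chi_sF_{12}-A_s\|_\tau^2\leq C\delta$, and for small
  $\delta$ the proposition follows from \eqref{eq:dA}.
\end{proof}

\noindent The number $|F|$ corresponds to the ratio $\gamma$ in \cite{AHH12}
between the area form and the symplectic form. It plays the role of the tension
of a sheet, and the next theorem says that $\Theta$ is a sum of tensions.

\begin{theorem}\label{thm:int}
  Let $\nu$ and $V=(\Sigma,\Theta)$ be as in Theorem \ref{thm:rect}.
  \begin{enumerate}
  \item One has $|F|\leq\Theta(x)$ for $\nu$-almost every $(x,F)$, and
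    \begin{align*}
      \Ha(\Sigma)^2\leq\lim\tau(1)\tau(\gh^2)=\lim4\pi^2NE.
    \end{align*}
  \item Let $\Gamma\subset[0,\infty)$ be a closed set which contains $0$ and is
    closed under addition. If $|F|\in\Gamma$ $\nu$-almost everywhere, then
    $\Theta\in\Gamma$ $\Ha$-almost everywhere.
  \item If $\tau(|\gh^2-1|)\to0$, then $V$ is an integral varifold of mass
    $\lim2\pi\hbar N$, and $\tau(\varphi(X))\to\int_\Sigma\varphi\,\Theta\,d\Ha$
    for every polynomial $\varphi$.
  \end{enumerate}
\end{theorem}

\begin{proof}
  Consider a good point, placed at the origin. Fix $0<\eps<1$, and take $s$ small
  and $\ell$ as in Proposition \ref{prop:strong}. Inequalities involving $\alpha$
  are understood in the limit along $\omega$. Partition
  $J=\{\lambda^{-1}\leq|c|\leq\lambda\}$ into finitely many intervals $I_l$, pick
  $c_l\in I_l$, and put
  \begin{align*}
    P_l=\one_{\Ball_s}(x)\one_{I_l}(F_{12}),\qquad A=\sum_lc_lP_l.
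  \end{align*}
  If $\lambda$ is large and the partition is fine enough, then
  $\|A-A_s\|_\tau\leq\eps s$, and Lemma \ref{lem:count} provides integer-valued
  functions $n_l\geq0$ with
  \begin{align}\label{eq:nl}
    \sum_l|c_l|\,\big\||c_l|d_{P_l}-n_l\big\|_{L^1}\leq\eps s^2.
  \end{align}
  We represent the $P_l$ by orthogonal projections, so that
  $d_A=\sum c_l^2d_{P_l}$. Since $\|A\|_\tau\leq Cs$, it follows from
  \eqref{eq:dA}, \eqref{eq:nl} and Proposition \ref{prop:strong} that
  \begin{align}\label{eq:w}
    w=\sum_l|c_l|n_l\qquad\text{satisfies}\qquad
    \|w-\theta_0\one_{\Disc_s}\|_{L^1}\leq C\eps s^2.
  \end{align}
  Moreover, for small $s$, \eqref{eq:tilt} gives
  \begin{align}\label{eq:FA}
    \int_{x\in\Ball_s}(|F|-|A|)^2d\nu\leq C\eps^2s^2.
  \end{align}

  To prove (2), note that $\dist(\cdot,\Gamma)$ is subadditive and
  $\dist(|c|,\Gamma)\leq|c|$. By \eqref{eq:nl} and \eqref{eq:FA},
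  \begin{align*}
    \int\dist(w,\Gamma)\leq\sum_l\dist(|c_l|,\Gamma)\int n_l
    \leq\int\dist(|A|,\Gamma)|A|\,d\nu+\eps s^2\leq C\eps s^2.
  \end{align*}
  With \eqref{eq:w} this gives $\dist(\theta_0,\Gamma)\leq C\eps$, and hence
  $\theta_0\in\Gamma$.

  To prove (1), let $\theta_0<b<b'$. At a point where $n_l\neq0$ for some
  $|c_l|\geq b$, we have $w\geq b$, because $n_l$ is an integer. Therefore
  \begin{align*}
    \sum_{|c_l|\geq b}|c_l|n_l\leq\frac{b}{b-\theta_0}\,(w-\theta_0)_+.
  \end{align*}
  Integrating, and using \eqref{eq:nl} and \eqref{eq:w}, we get
  $\int_{|A|\geq b}A^2d\nu\leq C\eps s^2$. Where $|F|>b'$ and $|A|<b$, one has
  $|F|\leq C(|F|-|A|)$. So \eqref{eq:FA} shows that the $x$-marginal $\mu_{b'}$ of
  $|F|^2\one(|F|>b')\nu$ satisfies $\mu_{b'}(\Ball_s)\leq C\eps s^2$. The
  derivative of $\mu_{b'}\leq\mu$ with respect to $\mu$ thus vanishes at every
  good point with $\Theta<b'$, that is, $\mu_{b'}(\{\Theta<b'\})=0$. Taking all
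  rational $b'$ gives $|F|\leq\Theta$. Consequently
  \begin{align*}
    \Ha(\Sigma)=\int_{x\in\Sigma}\frac{|F|^2}{\Theta(x)}\,d\nu\leq\int|F|\,d\nu
    \leq\Big(\int d\nu\int|F|^2d\nu\Big)^{1/2}.
  \end{align*}

  Under the hypothesis of (3) one has $|F|=1$ almost everywhere. The $x$-marginal
  of $\nu$ is then $\mu$, and (2) applies with $\Gamma=\{0,1,2,\ldots\}$.
\end{proof}

\begin{example}\label{ex:sharp}
  Let $S_1,S_2,S_3$ be the spin matrices of size $N_0$. The fuzzy sphere
  $X_i=2\varrho S_i/\sqrt{N_0^2-1}$, with $\hbar=2\varrho^2/\sqrt{N_0^2-1}$,
  satisfies $\gh^2=1$ and $\Dh X_i=-2X_i/\varrho^2$. Take the direct sum of $k$
  translated copies with $\varrho=k^{-1/2}$, whose centres become equidistributed
  in the unit cube as $k,N_0\to\infty$. The first two bounds in \eqref{eq:hyp}
  hold and $\tau(|\Dh X_i|)\leq C\sqrt k$, but the limit $\mu$ is a multiple of
  Lebesgue measure on the cube. Since $k$ may grow arbitrarily slowly, the constant
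  in the third bound cannot be replaced by any function of $\hbar$ tending to
  infinity.
\end{example}

\section{Quantum minimal surfaces}\label{sec:qms}

\noindent The theorems above apply to all bounded solutions, of size $O(1/\hbar)$,
of equations that express $\Dh X_i$ as a fixed polynomial in $X$. This includes
the rotating solutions of the membrane matrix model considered in \cite{AH10}. Let
us now turn to minimal surfaces.

\subsection{Flat tori}

\noindent For $Z_1,\ldots,Z_n\in U(N)$, $n\geq2$, define hermitian matrices by
$Z_a=X_{2a-1}+iX_{2a}$, and let $\mathbb T^n\subset\R^{2n}$ be the product of $n$
unit circles. Since $[X_{2a-1},X_{2a}]=0$ and
$\|[Z_a,Z_b^*]\|_2=\|[Z_a,Z_b]\|_2$, the action \eqref{eq:action} is $S=NE$. When
$S\neq0$ we put $\hbar=\sqrt S/N$, which is the value for which
$N^{-1}\Tr\gh^2=1$.

\begin{theorem}\label{thm:torus}
  Consider a sequence of non-commuting critical points of $S$ on $U(N)^n$, with
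  $N\to\infty$ and $S\to S_\infty<\infty$. Then $S_\infty\geq c_n>0$, and the
  sequence has bounded first variation. Every limit varifold $V$ is a stationary
  rectifiable varifold in $\mathbb T^n$, and
  \begin{align*}
    \Ha(\spt V)\leq\operatorname{mass}(V)=2\pi\sqrt{S_\infty}.
  \end{align*}
  If $\gh^2\geq c>0$ along the sequence, then an open dense subset of $\spt V$ is
  a smooth minimal surface. If $N^{-1}\Tr|\gh^2-1|\to0$, then the same holds and
  $V$ is integral.
\end{theorem}

\begin{proof}
  Under the variation $\delta Z_a=iAZ_a$, with $A$ hermitian, one has
  $\delta E=2\Re\Tr\big(iAZ_a(\Lap Z_a)^*\big)$. Thus $Z$ is critical if and only
  if each $\Lambda_a=(\Lap Z_a)Z_a^*$ is hermitian. Expanding
  $\Lap(Z_aZ_a^*)=0$ then gives
  \begin{align*}
    \Lambda_a=\sum_k[X_k,Z_a][X_k,Z_a]^*\geq0,\qquad\sum_a\Tr\Lambda_a=2E.
  \end{align*}
  Hence $H\leq4E=4N\hbar^2=4\sqrt S\,\hbar$, which proves \eqref{eq:hyp}. For
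  $\lambda=\hbar/4n$ one has $t(\lambda)\geq E/2$, so Theorem \ref{thm:sobolev}
  gives $E^3\leq CE^4/\hbar$. This says that $\sqrt S=E/\hbar\geq1/C$.

  The joint spectrum of $X$ in the norm quotient lies in $\mathbb T^n$, and so
  does $\spt V$. The mass of $V$ is $\lim\tau(\gh^2)=2\pi\sqrt{S_\infty}$. Let
  $\xi$ be the vector field with complex components $i\varphi_az_a$, where the
  $\varphi_a$ are real polynomials, and order these so that $\varphi_a(X)$ is
  hermitian. Then $i\varphi_a(X)Z_a$ is an admissible variation, and Theorem
  \ref{thm:rect}(3) gives $\delta V(\xi)=0$. Such fields are $C^1$-dense among the
  tangent fields of $\mathbb T^n$, so $V$ is stationary.

  Let us estimate the area of the support. Let $\rho$ be the $x$-marginal of
  $\nu$, so that $\mu\leq\Theta^2\rho$ by Theorem \ref{thm:int}(1). Consider
  geodesic balls of $\mathbb T^n$ about a point $z$, with radii
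  $s_k=s(1+2^{-k})$, $s<1$. By (A2),
  $\Theta\leq C4^ks^{-2}\mu(\Ball_{s_k})$ almost everywhere in $\Ball_{s_{k+1}}$.
  Hence $a_k=s^{-4}\mu(\Ball_{s_k})\rho(\Ball_{2s})$ satisfies
  $a_{k+1}\leq C16^ka_k^2$. If $a_0$ is small enough, then $a_k\to0$ and
  $\mu(\Ball_s)=0$. It follows that
  \begin{align*}
    s^4\leq C\mu(\Ball_{2s}(z))\,\rho(\Ball_{2s}(z))\qquad\text{for all }z\in\spt V.
  \end{align*}
  Sum the square roots over a maximal $4s$-separated subset of a compact set
  $G\subset\spt V$, and let $s\to0$. This gives $\Ha(G)\leq C\mu(G)^{1/2}$. Thus
  $\Ha(\spt V)$ is finite and $\Ha(\spt V\setminus\Sigma)=0$, and the area bound
  follows from Theorem \ref{thm:int}(1). The last two assertions follow from
  Theorem \ref{thm:int}(1), (3) and (A2).
\end{proof}

\begin{remark}
  Integrality requires some condition on $\gh$, because different sheets may have
  different tensions. For the direct sum of two clock and shift pairs, with ratio
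  of sizes tending to $q^2$, the limit is $\mathbb T^2$ with multiplicity $q+1/q$.
  For this reason the limiting action is described here by a mass with real
  multiplicities, and not by the integer combinations proposed in \cite{AHK19}. In
  the integral case, the recent preprint \cite{OAI26} implies that $\spt V$ is
  smooth outside a set of zero area. We have not used that result.
\end{remark}

\subsection{Spheres}

\noindent Under the constraint $\sum X_i^2=1$, the Euler--Lagrange equations of
$\tau(\gh^2)$ with a hermitian multiplier $\Lambda$ are
\begin{align}\label{eq:sphere}
  \Dh X_i=-(\Lambda X_i+X_i\Lambda),\qquad\sum_iX_i^2=1.
\end{align}
The case $\Lambda=1$ gives the noncommutative minimal surfaces in spheres of
\cite{AH10}.

\begin{theorem}\label{thm:sphere}
  For a sequence of solutions of \eqref{eq:sphere} with $\hbar\to0$ and with
  $\hbar N$ and $\tau(|\Lambda|)$ bounded, every limit varifold is stationary in
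  $S^{m-1}$. If $\Lambda=1$, then it is integral and has mass $\lim2\pi\hbar N$.
\end{theorem}

\begin{proof}
  The bounds \eqref{eq:hyp} are immediate, and the joint spectrum in the norm
  quotient lies in the sphere. If the polynomial field $\xi$ is tangent to the
  sphere, then $\|\sum_i(X_i\xi_i(X)+\xi_i(X)X_i)\|\to0$, so that
  $\delta V(\xi)=0$ by Theorem \ref{thm:rect}(3). Such fields are $C^1$-dense among
  the tangent fields. If $\Lambda=1$, then $0=\Dh(\sum X_i^2)=4\gh^2-4$, and
  Theorem \ref{thm:int}(3) applies.
\end{proof}

\subsection{The Willmore energy and the discrete Euler characteristic}

\noindent Let us finally return to the problem of reading the topology from the
matrices. We define the discrete Willmore energy, and recall the discrete Euler
characteristic of \cite{AHH12} in the case $\gamma=1$:
\begin{align*}
  \hat W=\sum_i\|\Dh X_i\|_\tau^2,\qquad
  4\pi\hat\chi=\hat W-\frac12\sum_{i,j,l}\|\{X_l,\Fh_{ij}\}\|_\tau^2.
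\end{align*}
Below, $\vec H$ denotes the trace of the second fundamental form.

\begin{theorem}
  Let $\hbar\to0$ and $\tau(|\gh^2-1|)\to0$. Assume that $\|X_i\|$ and $\hat W$
  are bounded and that $\hbar N$ has a finite positive limit. Then
  $\liminf\hat W\geq16\pi$, and round fuzzy spheres attain this value. If the
  limit varifold along a subsequence is $k$ times a closed smooth embedded surface
  $\Sigma$, then along that subsequence
  \begin{align}\label{eq:genus}
    \liminf\big(\hat W-4\pi\hat\chi\big)\geq
    k\Big(\int_\Sigma|\vec H|^2-4\pi\chi(\Sigma)\Big).
  \end{align}
  For solutions of \eqref{eq:sphere} with $\Lambda=1$, this gives
  $k\chi(\Sigma)\geq\limsup\hat\chi$.
\end{theorem}

\begin{proof}
  By the Cauchy--Schwarz inequality the sequence has bounded first variation. By
  Theorems \ref{thm:rect}(3) and \ref{thm:int}(3), any limit is a non-zero integral
  varifold with compact support, and
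  $|\delta V(\xi)|^2\leq\liminf\hat W\int|\xi|^2d\mu$ along the corresponding
  subsequence. The generalized mean curvature of such a varifold satisfies
  $\int|\vec H|^2d\mu\geq16\pi$ \cite[Appendix A]{KS04}. For the unit fuzzy sphere,
  $\hat W=4\tau(1)\to16\pi$.

  To prove \eqref{eq:genus}, use on $\Sigma$ the Poisson bracket of the area form.
  Its sign is irrelevant below, so $\Sigma$ need not be orientable. For a real
  polynomial $\varphi$, ordered so that $\varphi(X)$ is hermitian, Theorem
  \ref{thm:rect} gives
  \begin{align*}
    \tau\big(\varphi(X)\{X_l,\Fh_{ij}\}\big)&=-\tau\big(\{X_l,\varphi(X)\}\Fh_{ij}\big)\\
    &\to-k\int_\Sigma\{x_l,\varphi\}\{x_i,x_j\}=k\int_\Sigma\varphi\,\{x_l,\{x_i,x_j\}\}.
  \end{align*}
  Also $\tau(\varphi(X)^2)\to k\int_\Sigma\varphi^2$, and polynomials are dense in
  $L^2(\Sigma)$. Hence
  \begin{align*}
    \liminf\|\{X_l,\Fh_{ij}\}\|_\tau^2\geq k\int_\Sigma\{x_l,\{x_i,x_j\}\}^2.
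  \end{align*}
  By \cite[(1.1)]{AHH12}, $\frac12\sum\{x_l,\{x_i,x_j\}\}^2=|\vec H|^2-2K$, where
  $K$ is the Gaussian curvature, and \eqref{eq:genus} follows from the
  Gauss--Bonnet theorem. For solutions of \eqref{eq:sphere} with $\Lambda=1$, the
  surface $\Sigma$ is minimal in the unit sphere by Theorem \ref{thm:sphere}, so
  that $\hat W=4\tau(1)\to k\int_\Sigma|\vec H|^2$.
\end{proof}

\end{document}
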